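\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\og}{\overline g}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\A}{\mathcal A}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[Minimal surface areas determine three-manifolds]{Minimal surface areas determine every compact oriented Riemannian three-manifold}
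\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact oriented Riemannian three-manifold is determined up to isometry by the areas of the immersed minimal surfaces whose boundaries lie in a known exterior region. No foliation, non-trapping, curvature or topological assumption is made. For a closed manifold the known region may be an arbitrarily small ball. The main step is an existence theorem in dimensions $3$ to $7$: every tangent hyperplane is tangent to a compact immersed minimal hypersurface with boundary in the known region. We also show that the area data of a single minimal surface, stable or not, determine the ambient metric near it.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT} recently proved that a three-manifold foliated by minimal surfaces is determined by the areas of the leaves and of their perturbations. Without a foliation they obtained rigidity for Einstein metrics, under a non-trapping condition and the assumption $\pi_1(M,\p M)=0$. In this paper we remove all of these hypotheses. In exchange, our data include immersed surfaces and not only embedded ones.

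Throughout, $(X,\og)$ is a smooth connected Riemannian manifold without boundary, of dimension $n+1\ge3$, and $\Omega\subset X$ is a nonempty open set with $X\setminus\Omega$ compact. In the setting of \cite{CLLT}, $X$ is the interior of a collar enlargement of a compact manifold $M$ with boundary, and $\Omega=X\setminus M$. One may also take $X$ closed and $\Omega$ any ball.

By a \emph{hypersurface} we mean a smooth immersion of a compact connected $n$-manifold $\Sigma$ into $X$, with a chosen unit normal $N$. It is \emph{anchored} if $\p\Sigma$ is nonempty and is mapped into $\Omega$. We write $g$ for the induced metric, $A=\nabla N$, $H=\tr A$, and
\[
L=-\Delta_g-|A|^2-\Ric(N,N).
\]
Solutions of $Lv=0$ are called Jacobi fields. We call $\Sigma$ \emph{non-degenerate} if $0$ is not a Dirichlet eigenvalue of $L$, and \emph{strictly stable} if all these eigenvalues are positive. The \emph{Fermi neighbourhood} of $\Sigma$ is $\Sigma\times(-\eps,\eps)$ with the metric pulled back by $(x,s)\mapsto\exp_x(sN)$.

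Let $\Sigma$ be minimal and non-degenerate, and let $W_\delta$ be the set of $f\in C^\infty(\p\Sigma)$ of $C^{2,\gamma}$ norm less than $\delta$, with $\gamma\in(0,1)$ fixed. For small $\delta$, each $f\in W_\delta$ is the boundary value of a unique small minimal graph $\Sigma^f$ in the Fermi neighbourhood. Its area is denoted by $\A_\Sigma(f)$.

\medskip
\noindent\textbf{The exterior area data.}
Let $(X_1,\og_1)$ and $(X_2,\og_2)$ contain a common set $\Omega$ as above, on which $\og_1=\og_2$. Let $\Sigma_j$ be non-degenerate anchored minimal hypersurfaces of $X_j$. We say that \emph{their area data agree} if they coincide, with their normals, on a collar of their boundaries, and $\A_{\Sigma_1}=\A_{\Sigma_2}$ on $W_\delta$ for some $\delta>0$. We then call each a \emph{counterpart} of the other. We write
\[
\A_1=\A_2
\]
if every non-degenerate anchored minimal hypersurface of either manifold has a counterpart in the other. This is the definition of \cite{CLLT} with two changes. Immersions are allowed, and counterparts are required to coincide only near their boundaries.

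From the theory of inverse problems we need only the following linear result.

\begin{thmA}[{\cite[Theorem 1.1]{CLT}}]\label{thm:A}
Let $(\Sigma_j,g_j)$, $j=1,2$, be compact connected oriented surfaces with the same boundary. Let $q_j\in C^\infty(\Sigma_j)$ be such that $0$ is not a Dirichlet eigenvalue of $-\Delta_{g_j}+q_j$. If the two Dirichlet-to-Neumann maps agree, then there are a diffeomorphism $F:\Sigma_1\to\Sigma_2$ fixing the boundary and a smooth function $\lambda>0$ with $F^*g_2=\lambda^2g_1$ and $F^*q_2=\lambda^{-2}q_1$.
\end{thmA}

Our main result is the following.

\begin{thm}[Recovery of an arbitrary three-manifold]\label{thm:main}
Let $X_1$ and $X_2$ be oriented and three-dimensional. If $\A_1=\A_2$, then there is an isometry $(X_1,\og_1)\to(X_2,\og_2)$ which is the identity on $\Omega$.
\end{thm}

In the setting of \cite{CLLT} this isometry restricts to a boundary-fixing isometry $M_1\to M_2$. No geometric assumption is needed because, for immersed hypersurfaces, the non-trapping condition always holds.

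\begin{thm}[Every manifold is non-trapping]\label{thm:exist}
Let $3\le n+1\le7$. For every $p\in X$ and every unit vector $\nu\in T_pX$ there is a non-degenerate anchored minimal hypersurface with an interior point at $p$ and normal $\nu$ there.
\end{thm}

The other ingredient is a local theorem, which uses the data of one hypersurface only.

\begin{thm}[Recovery near one hypersurface]\label{thm:local}
Let $\Sigma_1$ and $\Sigma_2$ be non-degenerate anchored minimal hypersurfaces of $X_1$ and $X_2$ whose area data agree. Assume that either
\begin{enumerate}
\item[(a)] $n=2$ and both surfaces are orientable, or
\item[(b)] $n\ge3$, both are strictly stable, and some diffeomorphism $\Sigma_1\to\Sigma_2$ fixes the boundary.
\end{enumerate}
Then there is a diffeomorphism $F:\Sigma_1\to\Sigma_2$, equal to the identity near the boundary, such that $(x,s)\mapsto(F(x),s)$ is an isometry of Fermi neighbourhoods for some $\eps>0$.
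\end{thm}

Case (b) rests on the recent preprint \cite{OAI}, whose result is recalled in Section \ref{sec:linear}. Theorems \ref{thm:main} and \ref{thm:exist} do not depend on that preprint.

For $n=2$ the next corollary gives the isometry of \cite[Theorems 1.1 and 1.2]{CLLT} from the same data, without requiring a foliation of the second manifold. For $n\ge3$ it extends those theorems to higher dimensions. Foliations are understood as in \cite{CLLT}: they are smooth up to the boundaries of their compact embedded anchored leaves.

\begin{cor}\label{cor:fol}
Let $\mathcal U\subset X_1$ be foliated by minimal hypersurfaces $\Sigma_1^t$, each having a counterpart $\Sigma_2^t$ as in Theorem \ref{thm:local}. Then there is a local isometry $\mathcal U\to X_2$ which maps $\Sigma_1^t$ onto $\Sigma_2^t$ and is the identity near the boundaries of the leaves. It is injective if the $\Sigma_2^t$ are embedded and pairwise disjoint.
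\end{cor}

\begin{rmk}[What is not proved]
The hypersurfaces produced by Theorem \ref{thm:exist} are in general unstable and have self-intersections. We do not know whether Theorems \ref{thm:main} and \ref{thm:exist} hold with embedded hypersurfaces only. As in \cite{CLLT}, the data are areas of solution branches, not least areas. In dimensions $4$ to $7$ our proof of Theorem \ref{thm:main} lacks exactly one ingredient, namely the linear statement \eqref{eq:C} below for unstable hypersurfaces.
\end{rmk}

\subsection{Motivation}
Recovering a metric from minimal areas is a higher-dimensional version of the boundary and lens rigidity problems. Its mathematical study began with Alexakis, Balehowsky and Nachman \cite{ABN}. For geodesics the analogue of Theorem \ref{thm:main} is false: in the presence of trapped geodesics there are non-isometric manifolds with the same lens data \cite{CrK}.

The problem also arises in holography, where minimal areas represent entanglement entropies \cite{RT}. Area-minimizing surfaces need not enter a region that lies behind a narrow neck. Theorem \ref{thm:exist} shows that other minimal surfaces always do.

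\subsection{Novelty of the results}
The closest works are \cite{ABN,CLT,CLLT,BLST,ALLS}.

\textbf{No assumptions on the manifold.} The results of \cite{ABN} and the main theorem of \cite{CLLT} need a minimal foliation. The work \cite{BLST} treats conformal perturbations of analytic metrics under an ampleness condition, and \cite{ALLS} proves local rigidity for an open dense set of area simple metrics. These last two works use much smaller, finite-dimensional, data sets than ours.

\textbf{Closed minimal surfaces are allowed.} The existence results used for non-trapping in \cite{CLLT,BLST} are those of Chodosh and Ketover \cite{CK} and Mazet and Rosenberg \cite{MR}. They give embedded surfaces, but only in dimension three and in the absence of closed minimal surfaces.

\textbf{One surface determines a neighbourhood.} From the data of one surface, \cite{CLT,CLLT} recover the ambient metric to second order along it. We recover it on an open set. The proof uses the Poisson embedding idea of \cite{LLS} and needs no higher-order linearization.

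\textbf{Method.} We first show that a hypersurface which is not minimal can be made minimal by attaching many small catenoidal necks, each leading to an anchored minimal hypersurface. The analysis of one neck follows \cite{MPP,FP}, and balancing mean curvature by many necks is an idea from doubling constructions such as \cite{KY}. It follows that no minimal hypersurface can cross from the accessible set into its complement $K$. If $K\ne\emptyset$, we then deform the metric away from $K$ so that the volume grows faster than the area of any closed minimal hypersurface. This contradicts the Weyl law for the volume spectrum \cite{LMN}. Using the Weyl law in this way goes back to \cite{IMN,MNS}. Wang \cite{Wa} used it to find free boundary minimal hypersurfaces with nonempty boundary for generic metrics. Our argument needs no genericity. The deformation is built from $\log\dist(\cdot,K)$, by an analogue of Oka's lemma which in Euclidean space is due to Harvey and Lawson \cite{HL}.

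\section{The minimal surface equation and its linearization}\label{sec:linear}

Dirichlet eigenvalues increase strictly when a domain shrinks. Hence any hypersurface with nonempty boundary becomes non-degenerate after an arbitrarily small collar is removed. We call this \emph{shrinking}.

\subsection{Jets of Jacobi fields}
The following form of Runge approximation is standard, compare \cite{LLS,BLST}.

\begin{lem}\label{lem:runge}
Let $S$ be a non-degenerate hypersurface with nonempty boundary. The $2$-jets of Jacobi fields at distinct interior points $x_1,\dots,x_k$ are subject only to the conditions $Lv(x_i)=0$. In particular, the $1$-jets are arbitrary.
\end{lem}
\begin{proof}
Let $\Theta$ be a distribution of order at most two, supported at the $x_i$, which annihilates all Jacobi fields. Solve $Lw=\Theta$ with $w|_{\p S}=0$. By Green's formula $w$ also has zero Neumann data. The complement of the $x_i$ is connected, so unique continuation shows that $w$ is supported at the $x_i$. The elliptic operator $L$ raises the order of such a distribution by exactly two. Hence $w=\sum c_i\delta_{x_i}$, and $\Theta$ is a combination of the functionals $v\mapsto Lv(x_i)$.
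\end{proof}

\subsection{Graphs with prescribed mean curvature}
From now on
\[
\alpha=1-\frac1{2n}.
\]
Let $S$ be a hypersurface with nonempty boundary, not necessarily minimal. For small $u\in C^{1,\alpha}(S)$ let $S_u$ be the graph of $u$ in the Fermi neighbourhood, and let $H(u)$ be its mean curvature, regarded as a distribution on $S$. Let $C^{-1,\alpha}(S)$ be the space of distributions $\operatorname{div}V+b$ with $V,b\in C^\alpha$, with the quotient norm $\norm{\cdot}_{-1,\alpha}$.

Up to a positive smooth factor depending on $(x,u)$, $H(u)$ is the Euler--Lagrange expression of the area. Therefore $u\mapsto H(u)$ is a smooth map $C^{1,\alpha}\to C^{-1,\alpha}$ near $0$, with derivative $L$ at $0$. The Dirichlet inverse of $\Delta$ maps $L^\infty$ compactly into $C^{1,\alpha}$, so
\begin{equation}\label{eq:weak}
\sup_k\norm{\mu_k}_{L^\infty}<\infty\ \text{ and }\ \mu_k\rightharpoonup\mu\quad\Longrightarrow\quad\norm{\mu_k-\mu}_{-1,\alpha}\to0 .
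\end{equation}
We regard unit normals as points of the unit sphere bundle $SX$, so that they include their base points.

\begin{lem}\label{lem:ift}
Let $S$ be non-degenerate and let $x_0$ be an interior point. For $(\mu,\xi)$ near $(H(0),N(x_0))$ in $C^{-1,\alpha}(S)\times SX$ there is $u\in C^{1,\alpha}(S)$, with smooth boundary values, such that $H(u)=\mu$ and $S_u$ has normal $\xi$ at a point near $x_0$. The function $u$ depends continuously on $(\mu,\xi)$, and
\[
\norm u_{C^{1,\alpha}}\le C\big(\norm{\mu-H(0)}_{-1,\alpha}+\dist(\xi,N(x_0))\big).
\]
The neighbourhood and the constant are uniform under small smooth perturbations of $S$ and $\og$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:runge} there is an $(n+1)$-dimensional space $V$ of smooth Jacobi fields realizing every $1$-jet at $x_0$. By Schauder theory in divergence form \cite[Section 8.11]{GT}, $L$ is an isomorphism from $C^{1,\alpha}_0$, the functions vanishing on $\p S$, onto $C^{-1,\alpha}$. Hence $u\mapsto(H(u),u(x),du(x))$, defined on $C_0^{1,\alpha}\oplus V$, has invertible derivative at $u=0$ when $x=x_0$. The map and its derivative depend continuously on $x$, $S$ and $\og$. Prescribing $\xi$ amounts to prescribing a point $x$ near $x_0$ and a $1$-jet there, so the implicit function theorem applies.
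\end{proof}

\begin{lem}\label{lem:disc}
Let $(x,t)$ be normal coordinates at $p$ and let $Q$ be a trace-free quadratic form in $x$. For small $s>0$ there is a minimal disc through $p$, with normal $\p_t$ there, which differs from $\{t=\frac12Q(x),\ |x|\le s\}$ by a displacement of size $O(s^3)$.
\end{lem}
\begin{proof}
Dilate by $1/s$. The metric is then Euclidean up to $O(s^2)$, and the graph of $\frac s2Q$ over the unit ball has mean curvature $O(s^2)$. Apply Lemma \ref{lem:ift} with $\mu=0$.
\end{proof}

\subsection{Consequences of the Calder\'on problem}
Let $\Sigma_1,\Sigma_2$ be as in Theorem \ref{thm:local}. The first variation of area expresses the derivative of $\A_{\Sigma_j}$ at $f$ through the $\p_s$-component of the conormal of $\Sigma_j^f$. Thus the two graphs have the same Cauchy data \cite[Lemma 3.2]{CLT}. By unique continuation they coincide over a fixed collar of $\p\Sigma_j$. Differentiating in $f$, we find that Jacobi fields $v_1,v_2$ of $\Sigma_1^f,\Sigma_2^f$ with the same boundary values also coincide over this collar. We call such fields \emph{corresponding}.

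We claim that for every $f\in W_\delta$, with $\delta$ small, there are a diffeomorphism $F_f:\Sigma_1^f\to\Sigma_2^f$ and a smooth function $\lambda>0$ such that
\begin{equation}\label{eq:C}
F_f^*g_2=\lambda^2g_1,\qquad v_2\circ F_f=c\,v_1,\qquad c=\lambda^{(2-n)/2},
\end{equation}
for all corresponding Jacobi fields. In case (a) this follows from Theorem \ref{thm:A}. In case (b) we use the following result.

\begin{thmA}[{\cite[full-boundary corollary of the main theorem]{OAI}}]\label{thm:B}
Let two smooth metrics be given on a compact connected manifold with nonempty boundary, of dimension at least three. If their harmonic extensions have the same Dirichlet energies for all smooth boundary values, then they differ by a diffeomorphism fixing the boundary.
\end{thmA}

By strict stability, the Jacobi fields $w_j$ of $\Sigma_j^f$ with boundary value $1$ are positive. The harmonic functions of $w_j^{4/(n-2)}g_j$ are the quotients $v_j/w_j$. These metrics and quotients agree over the collar, so Theorem \ref{thm:B} applies. It gives \eqref{eq:C} with $c=(w_2\circ F_f)/w_1$.

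\section{Recovery of the metric near one minimal surface}\label{sec:local}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We use only \eqref{eq:C}. The aim is to show that $F_f(q)$ depends on the point $q$ but not on the surface $\Sigma_1^f$ through it.

\emph{Step 1: dependence on $f$.} By Lemma \ref{lem:runge}, evaluations of Jacobi fields at distinct interior points are linearly independent. Hence the second identity in \eqref{eq:C} determines $F_f(q)$. Since corresponding fields agree over the collar, $F_f$ is the identity there.

Let $f$ range over a finite-dimensional subspace $P$, and parametrize Jacobi fields as the normal velocities of $\Sigma_j^{f+te}$ with $e\in C^\infty(\p\Sigma_1)$. For fixed $e$ they depend smoothly on $f$. Away from the collar, any limit point of $F_{f_k}(q_k)$, as $(f_k,q_k)\to(f,q)$, is an interior point at which evaluation is proportional to evaluation at $q$. It therefore equals $F_f(q)$, so $F_f(q)$ is continuous in $(f,q)$. By Lemma \ref{lem:runge}, suitable ratios $v^1/v^0,\dots,v^n/v^0$ of Jacobi fields are local coordinates, and $F_f$ preserves corresponding ratios. Hence $F_f(q)$, $c$ and $\lambda$ are smooth in $(f,q)$.

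Let $Y_1(f,x)$ be the point of $\Sigma_1^f$ over $x$, and set $Y_2(f,x)=F_f(Y_1(f,x))$. We pull all objects back to $\Sigma_1$ by $Y_j(f,\cdot)$. For a direction $e$ write
\[
\p_eY_j=v_jN_j+\sigma_j,\qquad v=v_1,\qquad T(v)=\sigma_2-\sigma_1,
\]
with $\sigma_j$ tangential. For fixed $f$, the vector field $T(v)$ depends linearly on the Jacobi field $v$ and vanishes over the collar. We show that $T=0$.

\emph{Step 2: $T(v)$ depends only on the $1$-jet of $v$.} The one-forms $\theta_j=\langle dY_j,N_j\rangle$ on $(P\cap W_\delta)\times\Sigma_1$ satisfy $\theta_2=c\,\theta_1$. Since $\nabla_eN_j=-\nabla v_j+A_j\sigma_j$, for two directions $e,e'$ we have
\[
d\theta_j(e,e')=dv_j'(\sigma_j)-dv_j(\sigma_j').
\]
At a point where $v=v'=0$ we have $dv_2=c\,dv$ and $dv_2'=c\,dv'$. There the identity $d\theta_2=c\,d\theta_1+dc\wedge\theta_1$ gives
\[
dv'(T(v))=dv(T(v')).
\]
The covector $dv'$ is arbitrary at that point, so $T(v)$ vanishes wherever the $1$-jet of $v$ does. Consequently
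\[
T(v)=B\,dv+vZ
\]
for a smooth symmetric tensor $B$ and a smooth vector field $Z$.

\emph{Step 3: $T=0$.} Differentiate $g_2=\lambda^2g_1$ in the direction $e$, using $\p_eg_j=2v_jA_j+\mathcal L_{\sigma_j}g_j$. Taking trace-free parts gives
\begin{equation}\label{eq:ck}
(\mathcal L_{T(v)}g_1)^\circ=2v\,(A_1-c\lambda^{-2}A_2).
\end{equation}
At a given point choose $v$ with zero $1$-jet and arbitrary trace-free Hessian $Q$. Then $(BQ+QB)^\circ=0$. Diagonalizing $B$ and taking $Q$ off-diagonal, we see that the eigenvalues of $B$ satisfy $b_i+b_k=0$ for $i\ne k$. If $n\ge3$, this gives $B=0$.

If $n=2$, then $B$ is trace-free. In an isothermal coordinate $z$ the $\p_z$-component of $T(v)$ is therefore $\beta v_z+yv$ for some functions $\beta,y$. At a zero of $v$ we have $v_{z\bar z}=0$, and \eqref{eq:ck} says that the $\p_{\bar z}$-derivative of this component vanishes:
\[
\beta_{\bar z}v_z+y\,\overline{v_z}=0 .
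\]
As $v_z\in\mathbb C$ is arbitrary, $\beta$ is holomorphic. Since $B$ vanishes over the collar, $B=0$ on the whole surface.

In all dimensions, \eqref{eq:ck} at a zero of $v$ now says that the symmetric product of $\nabla v$ and $Z$ is a multiple of the metric. Choosing $\nabla v=Z$ there gives $Z=0$.

\emph{Step 4: conclusion.} Since $T=0$, we have $dY_2=\Gamma\circ dY_1$, where the linear map $\Gamma$ equals $dF_f$ on the tangent plane and sends $N_1$ to $cN_2$. Fix an interior point $x$, and choose $P$ so that its Jacobi fields realize all $1$-jets at $x$. Then $N_1$ is a submersion into $SX_1$ near $(0,x)$. In particular $Y_1$ is a submersion there, and $\ker dY_1\subset\ker dY_2$. Hence locally $Y_2=\Phi\circ Y_1$ for a smooth map $\Phi$ with $d\Phi=\Gamma$.

At each point, every normal $N_1$ that occurs is an eigenvector of $d\Phi^*d\Phi$, and these normals fill an open set. So $d\Phi$ is conformal, which means that $c=\lambda$. As $c=\lambda^{(2-n)/2}$, we get $c=\lambda=1$. Thus $\Phi$ is a local isometry. It extends $F=F_0$ and maps $N_1$ to $N_2$, so in Fermi coordinates it is $(x,s)\mapsto(F(x),s)$. Over the collar this map is the identity, and compactness gives a uniform $\eps$.
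\end{proof}

\section{Attaching catenoidal necks}\label{sec:necks}

Let $E\subset SX$ be the set of normals $\pm N(x)$ at interior points of anchored minimal hypersurfaces, and let $U\subset X$ be its projection. Both sets are open, by shrinking and Lemma \ref{lem:ift}, and $\Omega\subset U$ by Lemma \ref{lem:disc}. Every anchored minimal hypersurface lies in $U$, so every point of $U$ is joined to $\Omega$ by a path in $U$. Theorem \ref{thm:exist} asserts that $E=SX$.

\subsection{One neck}
The unit catenoid is $\{(x,\pm\psi(|x|)):|x|\ge1\}$, where
\[
\psi(\rho)=\int_1^\rho(s^{2n-2}-1)^{-1/2}\,ds .
\]
We write $c_n=|S^{n-1}|$ and $|\mu|_r=\sup|\mu|+r^\alpha[\mu]_\alpha$. The next lemma, proved in Appendix \ref{app}, joins two discs by a neck and measures the effect on their mean curvatures.

\begin{lem}\label{lem:neck}
Fix $m,C_*\ge1$ and a compact subset of $X$. The following holds for all sufficiently small $r>0$. Let $a>0$ satisfy $a^{n-1}\le mr^n$, and set $h=a\psi(r/a)$. In normal coordinates $(x,t)$ centred in the compact set, let
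\[
D^\pm=\{t=\pm(h+\phi^\pm(x)):\ |x|\le3r\},
\]
where $\phi^\pm(0)=0$, $d\phi^\pm(0)=0$ and $|\nabla^2\phi^\pm|_r\le C_*r^{\alpha-1}$. Let $H^\pm(x)$ be the mean curvature of $D^\pm$ for the normal close to $\pm\p_t$. Then there are a $C^{2,\alpha}$ hypersurface $D\cong S^{n-1}\times[-1,1]$ and functions $\mu^\pm$, supported in $r\le|x|\le2r$, with these properties.
\begin{enumerate}
\item[(i)] The two ends of $D$ coincide with $D^\pm$ over $2r\le|x|\le3r$. If $H^+=\mu^+$ and $H^-=\mu^-$, then $D$ is minimal.
\item[(ii)] $|\mu^\pm|_r\le C(n)\,m$, and $\int\mu^\pm\,dx=-c_na^{n-1}+o(r^n)$ uniformly as $r\to0$.
\item[(iii)] For fixed $r$, the functions $\mu^\pm\in C^0$ depend continuously on $a$, on the coordinate system and on $\phi^\pm\in C^2$.
\end{enumerate}
\end{lem}

It is important that the bound in (ii) does not involve $C_*$. Note also that $h=o(r)$.

\subsection{Balancing mean curvature by many necks}

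\begin{prop}\label{prop:hold}
Let $S$ be a non-degenerate anchored hypersurface with $N(x)\in E$ for all $x\in\supp H$. Let $Z\subset S$ be a compact set of measure zero, let $x_0\in Z$ be an interior point of $S$, and let $\eta>0$. Then there are a function $u$ with
\[
\norm u_{C^1}<\eta,\qquad u(x_0)=0,\qquad du(x_0)=0,
\]
and an anchored minimal hypersurface $\wh S$ which contains, as an open subset, the part of $S_u$ over a neighbourhood of $Z\cup\p S$. In particular $N(x_0)\in E$.
\end{prop}
\begin{proof}
\emph{Step 1: the supporting hypersurfaces.} The set $\{\pm N(x):x\in\supp H\}$ is a compact subset of $E$. Hence there are $\theta,\eps>0$ and finitely many non-degenerate anchored minimal hypersurfaces, each with a marked point, with the following property. For every ball of radius $3\theta$ in $SX$ centred in this set, Lemma \ref{lem:ift} applies to one of them for all $\xi$ in the ball and all $\norm\mu_{-1,\alpha}\le\eps$. Decreasing $\eps$, we may assume that the lemma also applies to $S$ with $\xi=N(x_0)$ and $\norm{\mu-H}_{-1,\alpha}\le\eps$, and that the resulting $u$ has $\norm u_{C^1}<\eta$ and moves the normals of $S$ by less than $\theta$. We choose all neighbourhoods so small that the resulting graphs are anchored and as $C^{1,\alpha}$-small as needed below.

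For small $r$ choose a maximal $20r$-separated set $\{x_j\}\subset S$. Let $Q_j$ be its Voronoi cells, and put
\[
\tau_j=\int_{Q_j}H\,dV=O(r^n).
\]
Discard the indices with $\tau_j=0$ or $\dist(x_j,Z\cup\p S)<20r$. The cells of the second kind have total measure $o(1)$ as $r\to0$. For each remaining $j$ let $\sigma_j=\operatorname{sign}\tau_j$. Since $x_j$ is within $20r$ of $\supp H$, one of our finitely many hypersurfaces serves all $\xi$ within $2\theta$ of $\sigma_jN(x_j)$. Let $\Sigma_j$ be a separate copy of it.

\emph{Step 2: a map on prescribed mean curvatures.} For a constant $C_1$ fixed in Step 3, let $\mathcal K$ be the set of tuples $(\mu,(\mu_j))$ of functions on $S$ and on the $\Sigma_j$ with
\[
|\mu|_r\le C_1,\qquad|\mu_j|_r\le C_1,\qquad\norm{\mu-H}_{-1,\alpha}\le\eps,\qquad\norm{\mu_j}_{-1,\alpha}\le\eps .
\]
This set is convex and compact in the uniform norm. It contains $(H,(0))$ if $C_1$ is large.

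Given an element of $\mathcal K$, let $u$ be the solution on $S$ with data $(\mu,N(x_0))$. Let $J_j$ be the ratio of the area elements of $S_u$ and $S$ at $x_j$, and define
\[
c_na_j^{n-1}=J_j|\tau_j|,\qquad h_j=a_j\psi(r/a_j).
\]
Then $a_j^{n-1}\le mr^n$ with $m$ depending only on $S$. Let $\gamma_j$ be the geodesic whose initial velocity is $\sigma_j$ times the normal of $S_u$ at $x_j$. Let $u_j$ be the solution on $\Sigma_j$ with data $(\mu_j,\gamma_j'(2h_j))$.

Take normal coordinates at $\gamma_j(h_j)$ with $\p_t=\gamma_j'(h_j)$, using a frame that depends continuously on the data. By the Gauss lemma, $S_u$ and $(\Sigma_j)_{u_j}$ pass horizontally through $(0,-h_j)$ and $(0,h_j)$, respectively. So they contain discs $D_j^-$ and $D_j^+$ of the form in Lemma \ref{lem:neck}, with
\[
H_j^-=-\sigma_j\mu,\qquad H_j^+=\mu_j.
\]
The required bound on $\phi^\pm$ follows from the interior Schauder estimate on a ball of radius comparable to $r$, applied to $u$ minus its first-order Taylor polynomial. Indeed, this difference is $O(r^{1+\alpha})$, and the coefficients of the equation are bounded in $C^\alpha$. Hence $|\nabla^2u|_r\le C(C_1)r^{\alpha-1}$ on a smaller ball, and likewise for $u_j$.

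Lemma \ref{lem:neck} now gives hypersurfaces $D_j$ and functions $\mu_j^\pm$. We regard $\mu_j^-$ as a function on $S$ and $\mu_j^+$ as a function on $\Sigma_j$. The discs $D_j^-$ lie over the disjoint balls $B(x_j,6r)$. Define
\[
\mu'=-\sum_j\sigma_j\mu_j^-,\qquad\mu_j'=\mu_j^+ .
\]

\emph{Step 3: the map preserves $\mathcal K$.} The identifications of the discs with subsets of $S$ and $\Sigma_j$ are $2$-bi-Lipschitz. By (ii) we can therefore fix $C_1$, depending only on $S$, so that $|\mu'|_r\le C_1$ and $|\mu_j'|_r\le C_1$ for small $r$. On $D_j^-$ the area element of $S$ is $J_j^{-1}(1+O(r^\alpha))\,dx$. Hence
\[
\int_{B(x_j,6r)}\mu'\,dV=\sigma_jJ_j^{-1}c_na_j^{n-1}+o(r^n)=\tau_j+o(r^n).
\]
There are $O(r^{-n})$ cells, so $\mu'\rightharpoonup H$ as $r\to0$. Each $\mu_j'$ is supported in a set of measure $O(r^n)$, so $\mu_j'\rightharpoonup0$. Both statements hold uniformly on $\mathcal K$. By \eqref{eq:weak}, $(\mu',(\mu_j'))\in\mathcal K$ for small $r$. We fix such an $r$.

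\emph{Step 4: the fixed point.} The functions $u,u_j$ depend continuously on the element of $\mathcal K$ in $C^{1,\alpha}$. By the Schauder bound and interpolation, they also do so in $C^2$ near the discs. By (iii) our map is continuous, and Schauder's theorem gives a fixed point.

At the fixed point $H_j^\pm=\mu_j^\pm$, and $S_u$ and the $(\Sigma_j)_{u_j}$ are minimal outside the discs. Replace each pair $D_j^\pm$ by $D_j$, which is minimal by (i). The result $\wh S$ is connected, minimal and anchored, and it is smooth by elliptic regularity. It is two-sided because each $\Sigma_j$ is attached by a single neck. The discs avoid $Z\cup\p S$.
\end{proof}

\subsection{Properties of the accessible set}

\begin{lem}\label{lem:ample}
Every unit vector based at a point of $U$ belongs to $E$.
\end{lem}
\begin{proof}
Let $\Sigma$ be an anchored minimal hypersurface through $p$ with normal $\nu$, and let $\nu'\ne\pm\nu$ be a unit vector at $p$. Use Fermi coordinates $(y,t)$ of $\Sigma$ centred at this point and orthonormal there. The unit catenoid has normal $\nu'$ at some point $z_0$. For a large $T$ such that the part $|x|\le T$ of the catenoid is non-degenerate, translate this part by $-z_0$.

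Dilate the coordinates by $1/b$. As $b\to0$ the metric tends to the Euclidean one. So for small $b$, Lemma \ref{lem:ift} perturbs the catenoidal piece to a minimal hypersurface through $p$ with normal $\nu'$. Over $T/4\le|y|\le T/2$ its two ends are graphs of functions $f$ with $|\nabla f|+|f|/T=O(T^{-1}\log T)$. Cut these functions off within this annulus, and continue the two ends by two copies of $\Sigma$, each with a disc removed.

The resulting anchored hypersurface is minimal outside the two annuli. On the annuli its normals are close to $\pm\nu$ if $T$ is large and $b$ is then small, so they lie in the open set $E$. After shrinking, Proposition \ref{prop:hold} gives $\nu'\in E$.
\end{proof}

\begin{lem}\label{lem:sat}
A minimal hypersurface $\Sigma$ whose boundary is nonempty and lies in $U$ is contained in $U$.
\end{lem}
\begin{proof}
Choose a collar $\p\Sigma\times[0,\eps)$ whose thin Fermi neighbourhood is mapped into $U$. In $[0,\eps)\times(-\eps,\eps)$ take an immersed curve which comes in along the first axis, makes a loop, and leaves along the same axis. Its product with $\p\Sigma$ joins two copies of $\Sigma$, with a smaller collar removed, into a closed two-sided hypersurface. Remove a small disc from the joining part, and attach a thin tube which follows a path in $U$ and ends in $\Omega$.

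This gives an anchored hypersurface whose mean curvature is supported over $U$. By Lemma \ref{lem:ample} we may apply Proposition \ref{prop:hold} to it, after shrinking, with $x_0$ any point of $\Sigma$ outside the collar.
\end{proof}

\section{Absence of trapping}\label{sec:weyl}

By Lemma \ref{lem:ample} and shrinking, Theorem \ref{thm:exist} follows once the compact set
\[
K=X\setminus U
\]
is shown to be empty. In this section we assume that $K\ne\emptyset$ and derive a contradiction.

Choose a compact connected smooth domain $X'\subset X$ containing $X\setminus\Omega$ in its interior. Let $\wh X$ be its double, with a smooth metric $\og$ extending the given one on $X'$. If $X$ is closed, take $\wh X=X$. Then $\wh X$ is closed and connected, and $K\ne\wh X$. Put $d=\dist(\cdot,K)$ on $\wh X\setminus K$. For a hyperplane $P$, $\tr_P$ denotes the trace over $P$.

\subsection{The distance to the inaccessible set}

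\begin{lem}\label{lem:barrier}
Let $f$ be smooth near $p\in K$, with $|\nabla f(p)|=1$ and $f\le f(p)$ on $K$ near $p$. Then $\tr_P\nabla^2f(p)\le0$ for $P=\nabla f(p)^\perp$.
\end{lem}
\begin{proof}
Suppose that the trace is $n\kappa>0$. Apply Lemma \ref{lem:disc} with $\p_t=\nabla f(p)$ and $Q=\kappa\,\og|_P-\nabla^2f|_P$. On the boundary of the resulting disc, $f=f(p)+\kappa s^2/2+O(s^3)$. For small $s$ this boundary therefore lies in $U$. The disc contains $p\notin U$, which contradicts Lemma \ref{lem:sat}.
\end{proof}

\begin{lem}\label{lem:oka}
There is $C_0>0$ such that, almost everywhere on $\wh X\setminus K$,
\[
\Delta d\le C_0d\qquad\text{and}\qquad\tr_P\nabla^2\log d\le C_0\quad\text{for all hyperplanes }P .
\]
\end{lem}
\begin{proof}
The function $d$ is locally semiconcave, so it is twice differentiable at almost every point $x$. At such a point, $|\nabla d|=1$ gives $\nabla^2d(\nabla d,\cdot)=0$. Let $s=d(x)$, and let $\gamma:[0,s]\to\wh X$ be the minimizing geodesic from a point $p\in K$ to $x$. Let $e_1,\dots,e_n$ be a parallel orthonormal frame of $(\gamma')^\perp$ which diagonalizes $\nabla^2d(x)$, with eigenvalues $\kappa_i$.

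Choose functions $b_i$ on $[0,s]$, each equal to $1$ or to $1-t/s$. For small $z=(z_0,\dots,z_n)$ let $\ell(z)$ be the length of the curve
\[
t\mapsto\exp_{\gamma(t)}\Big((1-t/s)z_0\gamma'(t)+\sum_{i\ge1}b_i(t)z_ie_i(t)\Big).
\]
Its initial point has normal coordinates $z$ at $p$. The first and second variation formulas give $\nabla\ell(0)=-\gamma'(0)$ and
\[
\p_{z_i}^2\ell(0)\le\int_0^sb_i'(t)^2\,dt+Cs,\qquad i\ge1,
\]
where $C$ bounds the sectional curvature in absolute value.

Fix $\eps>0$. If $z$ is small and the initial point lies in $K$, then $\ell(z)$ is at least the value of $d$ at the endpoint. Hence
\[
f(z):=\tfrac12\sum_{i\ge1}(\kappa_i-\eps)b_i(s)^2z_i^2-\ell(z)\le-s=f(0).
\]
Apply Lemma \ref{lem:barrier} and let $\eps\to0$. Taking first all $b_i=1$, and then $b_k=1-t/s$ for a single $k$, we obtain with $C_0=nC+1$ that
\[
\sum_i\kappa_i\le C_0s,\qquad\sum_{i\ne k}\kappa_i\le\frac1s+C_0s .
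\]
The first inequality is $\Delta d\le C_0d$. If $P$ has unit normal $m_0\nabla d+\sum m_ke_k$, then
\[
\tr_P\nabla^2\log d=m_0^2\,\frac1s\sum_i\kappa_i+\sum_{k\ge1}m_k^2\Big(\frac1s\sum_{i\ne k}\kappa_i-\frac1{s^2}\Big)\le C_0 .\qedhere
\]
\end{proof}

We smooth $\log d$ by Richberg's method, see \cite[Section I.5.E]{De}.

\begin{lem}\label{lem:smooth}
For every $\eps>0$ there is $\varphi\in C^\infty(\wh X\setminus K)$ with $|\varphi-\log d|\le\eps$ and $\tr_P\nabla^2\varphi\le C_0+1$ for all hyperplanes $P$.
\end{lem}
\begin{proof}
Put $\varphi_0=\log d$. On a relatively compact coordinate ball, $\varphi_0$ is Lipschitz, $\nabla^2\varphi_0-C\og\le0$ for some $C$, and the singular part of the distributional Hessian is nonpositive. The metrics induced on a fixed coordinate hyperplane at points at distance $\delta$ agree up to a factor $1+O(\delta)$. Applying this to the nonpositive form $\nabla^2\varphi_0-C\og$, we see that the mollification of $\varphi_0$ at scale $\delta$ satisfies $\tr_P\nabla^2\le C_0+O(\delta)$.

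Choose locally finite covers by such balls $B_i\Subset B_i'$, and cutoffs $\theta_i\in C_c^\infty(B_i';[0,1])$ equal to $1$ on $B_i$. Put
\[
u_i=\varphi_i+\eps_i(1-2\theta_i),
\]
where $\varphi_i$ is a mollification with $|\varphi_i-\varphi_0|<\eps_i/4$ on $B_i'$. We take $\eps_i<\eps/2$ and the mollification scale so small that $\tr_P\nabla^2u_i\le C_0+1$. Define $\varphi(x)$ as the average of
\[
\min\{u_i(x)+s_i:\ x\in B_i'\}
\]
over independent variables $s_i$ with smooth densities supported in $|s_i|<\eps_i/4$.

We have $u_i+s_i<\varphi_0$ on $B_i$, and $u_i+s_i>\varphi_0$ near $\p B_i'$. So the index $i$ does not contribute near $\p B_i'$. Thus $\varphi$ is locally a smooth concave function of finitely many $u_i$, with nonnegative partial derivatives whose sum is one. The chain rule gives the claim.
\end{proof}

\begin{lem}\label{lem:flux}
For every $\Lambda>0$ there are $\varphi$ as in Lemma \ref{lem:smooth} and $\chi\in C_c^\infty(\wh X\setminus K;[0,1])$ with
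\[
-\int\chi\,\Delta\varphi\,dV>\Lambda .
\]
\end{lem}
\begin{proof}
Let $\mathfrak a(s)$ be the area of $\{d=s\}$. By semiconcavity, $\Delta d\le C_0d$ holds in the sense of distributions on $\wh X\setminus K$. Testing with functions of $d$ and using the coarea formula gives $\mathfrak a'\le C_0s\,\mathfrak a$ on $(0,\infty)$, in the sense of distributions. So $e^{-C_0s^2/2}\mathfrak a(s)$ is almost everywhere equal to a nonincreasing function. This function is not zero, hence $\mathfrak a(s)\ge c>0$ for almost all small $s$.

Let $\chi_0$ be the function of $d$ which is $0$ for $d\le\eta$, is $1$ for $d\ge2\eta$, and is affine in between. Then
\[
\int\langle\nabla\chi_0,\nabla\log d\rangle\,dV=\frac1\eta\int_\eta^{2\eta}\frac{\mathfrak a(s)}s\,ds\ge\frac{c\log2}{\eta}>\Lambda
\]
for small $\eta$. Mollifying $\chi_0$ gives $\chi$ with $-\int\Delta\chi\,\log d\,dV>\Lambda$. Finally choose $\varphi$ uniformly close to $\log d$ and integrate by parts.
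\end{proof}

\subsection{The volume spectrum}
Let $\omega_k(g)$, $k\ge1$, be the widths of a metric $g$ on $\wh X$. They are positive, and locally Lipschitz in $g$ for the $C^0$ norm \cite[Lemma 1]{MNS}. We use three published results, valid for $3\le n+1\le7$.
\begin{enumerate}
\item[(W1)] \cite{LMN} There is $a(n)>0$ with $k^{-1/(n+1)}\omega_k(g)\to a(n)\vol(g)^{n/(n+1)}$ as $k\to\infty$.
\item[(W2)] \cite[Lemma 2]{MNS} Let $q\ge4$. A smooth embedded path in the space of $C^q$ metrics has arbitrarily small smooth perturbations $g_t'$ with the following property. For every $k$ and almost every $t$ there are closed connected embedded $g_t'$-minimal hypersurfaces $\Sigma_l$, each of index at most $k$, and positive integers $m_l$, such that
\[
\omega_k(g_t')=\sum_lm_l|\Sigma_l|,\qquad\frac d{dt}\omega_k(g_t')=\sum_l\frac{m_l}2\int_{\Sigma_l}\tr_{\Sigma_l}\p_tg_t' .
\]
\item[(W3)] \cite{Sh} Let closed connected embedded hypersurfaces be minimal for a sequence of metrics converging to a smooth metric $g$ in $C^q$, with $q$ large. If their areas and indices are bounded, then a subsequence converges as varifolds to a positive multiple of a smooth closed connected embedded $g$-minimal hypersurface.
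\end{enumerate}
The hypersurfaces in (W2) and (W3) may be one-sided.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Take $\chi$ and $\varphi$ from Lemma \ref{lem:flux} with
\[
\Lambda=\frac{n+1}n(C_0+2)\vol(\og),
\]
and set
\[
\dot g=-\chi\nabla^2\varphi,\qquad g_t=\og+t\dot g,\qquad0\le t\le t_0 .
\]
These metrics agree with $\og$ on a fixed neighbourhood of $K$. We claim that if $t_0$ is small, every closed connected embedded $g_t$-minimal hypersurface $\Sigma$ satisfies
\begin{equation}\label{eq:key}
\int_\Sigma\tr_\Sigma\dot g\le(C_0+2)|\Sigma|,
\end{equation}
where traces and areas refer to $g_t$.

First we show that $\Sigma$ is either contained in $K$ or disjoint from $K$. Suppose not. Intersect $\Sigma$ with a smooth compact neighbourhood of $K$ in $X'$ on which $g_t=\og$ and whose boundary is transverse to $\Sigma$. Take a component which meets $K$. If it has no boundary, it is all of $\Sigma$, and we remove a small disc outside $K$. Passing to a two-sided cover if necessary, we obtain a $\og$-minimal hypersurface which meets $K$ and has nonempty boundary in $U$. This contradicts Lemma \ref{lem:sat}.

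If $\Sigma\subset K$, the left side of \eqref{eq:key} is zero. If $\Sigma\cap K=\emptyset$, then $\varphi$ is smooth near $\Sigma$, and minimality gives $\int_\Sigma\tr_\Sigma\nabla^2_{g_t}\varphi=0$. Moreover, for every hyperplane $P$,
\[
\tr_P^{g_t}\big(\dot g+\nabla^2_{g_t}\varphi\big)=(1-\chi)\tr_P^{\og}\nabla^2_{\og}\varphi+O(t)\le C_0+2 .
\]
The error $O(t)$ is uniform because it is supported in the compact set $\supp\chi$. This proves \eqref{eq:key}.

Fix $k$ and put
\[
\lambda_k=\frac1{t_0}\log\frac{\omega_k(g_{t_0})}{\omega_k(\og)} .
\]
Take perturbed paths $g_t^i\to g_t$ as in (W2). The function $\log\omega_k(g_t^i)$ is Lipschitz in $t$. So there is a time $t_i$, at which (W2) holds, where its derivative is at least $\lambda_k-o(1)$ as $i\to\infty$. One of the components $\Sigma^i$ in (W2) then satisfies
\[
\frac12\int_{\Sigma^i}\tr_{\Sigma^i}\p_tg^i_{t_i}\ge(\lambda_k-o(1))\,|\Sigma^i| .
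\]
The $\Sigma^i$ have bounded area and index. By (W3), the same inequality without the error holds for a closed connected embedded $g_t$-minimal hypersurface, for some $t\in[0,t_0]$, with $\dot g$ as the integrand. Now \eqref{eq:key} gives $\lambda_k\le(C_0+2)/2$.

Letting $k\to\infty$ and using (W1), we obtain
\[
\frac n{n+1}\cdot\frac1{t_0}\log\frac{\vol(g_{t_0})}{\vol(\og)}\le\frac{C_0+2}2 .
\]
Letting $t_0\to0$ gives $-\int\chi\Delta\varphi\,dV=\int\tr\dot g\,dV\le\Lambda$. This contradicts Lemma \ref{lem:flux}. Hence $K=\emptyset$.
\end{proof}

\section{Construction of the bulk isometry}\label{sec:global}

A \emph{continuation} along a curve or hypersurface in $X_1$ assigns to each of its points a germ of a local isometry from $X_1$ to $X_2$, in such a way that the germs at nearby points come from one local isometry. A local isometry is determined by its $1$-jet at a point. Hence two continuations which agree at one point agree everywhere.

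\begin{proof}[Proof of Corollary \ref{cor:fol}]
Theorem \ref{thm:local} gives a local isometry $\Phi_t$ on a neighbourhood of $\Sigma_1^t$. It is the identity near $\p\Sigma_1^t$ and maps $\Sigma_1^t$ diffeomorphically onto $\Sigma_2^t$. For $t'$ near $t$, both $\Phi_t$ and $\Phi_{t'}$ define continuations along $\Sigma_1^{t'}$. These agree near its boundary, hence everywhere. So the $\Phi_t$ fit together to a local isometry on $\mathcal U$ with the stated properties.
\end{proof}

Assume now the hypotheses of Theorem \ref{thm:main}. By Theorem \ref{thm:local}(a), every anchored minimal surface $\Sigma$ of $X_1$ carries a unique continuation $\Phi^\Sigma$ which is the identity near $\p\Sigma$. If $\Sigma$ is degenerate, we apply the theorem to a shrinking of $\Sigma$ and extend by the identity over the removed collar. The continuation extends to a Fermi neighbourhood of $\Sigma$. It remains to show that different surfaces, and different sheets of one surface, give the same germs.

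\begin{lem}\label{lem:consistent}
Let $x\in\Sigma$ and $x'\in\Sigma'$ be interior points of anchored minimal surfaces, both mapped to $p\in X_1$. Then $\Phi^\Sigma_x=\Phi^{\Sigma'}_{x'}$.
\end{lem}
\begin{proof}
Represent the two germs by local isometries $\phi,\phi'$ on a small ball $B$ about $p$. Take separate copies of $\Sigma$ and $\Sigma'$. Remove much smaller discs about $x$ and $x'$, and join the two new boundary circles by an immersed tube in $B$. After shrinking, this gives a non-degenerate anchored surface $S$. Let $Z\subset S$ be a curve which runs from the boundary of $S$ through $\Sigma$, then through the tube, and then through $\Sigma'$ back to the boundary.

By Theorem \ref{thm:exist} we have $E=SX_1$, so Proposition \ref{prop:hold} applies to $S$. It gives an anchored minimal surface $\wh S$ containing a curve $\wh Z$, arbitrarily close to $Z$, with endpoints on $\p\wh S$. Consider $\Phi^{\wh S}$ along $\wh Z$. It is the identity at both endpoints.

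The first arc of $\wh Z$ lies in the Fermi neighbourhood of $\Sigma$. There $\Phi^{\wh S}$ must equal the extension of $\Phi^\Sigma$, so it is given by $\phi$ at the end of this arc. The middle arc lies in $B$, so $\Phi^{\wh S}$ is given by $\phi$ along all of it. Starting from the other endpoint shows that it is also given by $\phi'$. Hence $\phi=\phi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $p\in X_1$, Theorem \ref{thm:exist} gives a non-degenerate anchored minimal surface $\Sigma$ with an interior point $x$ at $p$. Define $\Phi(p)=\Phi^\Sigma_x(p)$. By Lemma \ref{lem:consistent} this does not depend on the choices.

By Lemma \ref{lem:ift}, every point near $p$ lies on a small minimal graph over $\Sigma$. By uniqueness, the continuation along this graph is the restriction of the extension of $\Phi^\Sigma$. Hence $\Phi$ coincides with $\Phi^\Sigma_x$ near $p$, and $\Phi:X_1\to X_2$ is a local isometry. Using small minimal discs contained in $\Omega$, we see that $\Phi$ is the identity on $\Omega$.

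Exchanging the two manifolds gives a local isometry $\Psi:X_2\to X_1$ which is the identity on $\Omega$. The compositions $\Psi\circ\Phi$ and $\Phi\circ\Psi$ are local isometries of connected manifolds, equal to the identity on an open set. So both are the identity, and $\Phi$ is the required isometry.
\end{proof}

\appendix
\section{Construction of the neck}\label{app}

Let $\mathcal C$ be the unit catenoid and let $\rho=|x|$. Choose its normal $N$ to point up on the upper end and down on the lower end. Fix a smooth vector field $\wt N$ along $\mathcal C$ with $\langle\wt N,N\rangle>0$, equal to $N$ for $\rho\le2$ and to $\pm\p_t$ for $\rho\ge3$. Let $\mathcal C_v$ be the displacement of $\mathcal C$ by $v\wt N$. The linearization of its Euclidean mean curvature at $v=0$ is
\[
\mathcal Lv=L\big(\langle\wt N,N\rangle v\big).
\]
Let $\norm v_{k,\delta}$ be the supremum, over the points of $\mathcal C$, of $\rho^{-\delta}$ times the $C^{k,\alpha}$ norm of $v$ on the ball of radius $\rho/2$ about that point, dilated to unit size. The following lemma is standard in catenoid gluing, compare \cite{MPP,FP}.

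\begin{lem}\label{lem:cat}
The operator $\mathcal L$ has a right inverse $\mathcal G$ with $\norm{\mathcal Gf}_{2,3/2}\le C\norm f_{0,-1/2}$.
\end{lem}
\begin{proof}
The ends of $\mathcal C$ are asymptotically Euclidean and $|A|^2=O(\rho^{-2n})$, so the indicial roots of $L$ are integers. By the Fredholm theory on manifolds with conical ends \cite{LM}, in its H\"older version, $L$ is Fredholm between the stated spaces. Its cokernel consists of the Jacobi fields which are $O(\rho^{2-n-3/2})=o(\rho^{1-n})$.

Expand such a field in spherical harmonics. The rotationally symmetric Jacobi fields are spanned by those of vertical translation and of dilation. The first tends to $1$ and $-1$ on the two ends. The second is even in $t$, and tends to a nonzero limit or to infinity. So no nontrivial combination decays on both ends. Horizontal translations show that $\rho^{1-n}$ is a positive solution of the radial equation of degree one. For any degree at least one, the quotient of the radial part by $\rho^{1-n}$ tends to zero on both ends, and so vanishes by the maximum principle.

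Thus $L$ and $\mathcal L$ are surjective. Let $\mathcal Gf$ be the solution which is orthogonal in $L^2(\{\rho\le2\})$ to the finite-dimensional kernel.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:neck}]
Put $R=r/a$ and $\Lambda=C_*r^{\alpha-1}=C_*r^{-1/(2n)}$. Since $R\ge(mr)^{-1/(n-1)}$,
\begin{equation}\label{eq:small}
r\Lambda\to0\quad\text{and}\quad\Lambda R^{-1/2}\to0\qquad\text{as }r\to0 .
\end{equation}
Dilate the coordinates by $1/a$, and let $\mathcal H(v)$ be the mean curvature of $\mathcal C_v$ in the dilated metric, on the region $\rho\le3R$. Let $\chi(\rho)$ be a cutoff equal to $0$ for $\rho\le3$ and to $1$ for $\rho\ge4$. On the two ends put
\[
v_0=\chi\,a^{-1}\phi^\pm(ax),\qquad\mathcal E(w)=\mathcal H(v_0+w)-\chi\,aH^\pm(ax).
\]
The hypotheses on $\phi^\pm$ give $\norm{v_0}_{2,2}\le Ca\Lambda$ on $\rho\le3R$.

\emph{The initial error.} We claim that
\begin{equation}\label{eq:err}
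\norm{\mathcal E(0)}_{0,1-n}\le Ca\Lambda\qquad\text{on }\rho\le3R .
\end{equation}
On a fixed compact part of $\mathcal C$ this is clear. On the upper end, the mean curvature of the graph of a function $f$ has the form
\[
-B^{ij}(z,\nabla f)\p_{ij}f+aB^0(z,\nabla f),\qquad z=a(x,f(x)),
\]
with smooth coefficients. For $\rho\ge4$, $\mathcal C_{v_0}$ is the graph of $\psi+v_0$, and the dilated disc $D^+$ is the graph of $\psi(R)+v_0$. Let $z$ and $z'$ be the corresponding points, and put $\mathbf p=\nabla\psi+\nabla v_0$. Since $B^{ij}(0,\nabla\psi)\p_{ij}\psi=0$,
\begin{align*}
\mathcal E(0)={}&-\big[B^{ij}(z,\mathbf p)-B^{ij}(0,\nabla\psi)\big]\p_{ij}\psi\\
&-\big[B^{ij}(z,\mathbf p)-B^{ij}(z',\nabla v_0)\big]\p_{ij}v_0+a\big[B^0(z,\mathbf p)-B^0(z',\nabla v_0)\big].
\end{align*}
Here $|z|+|\nabla v_0|\le Ca\Lambda\rho$ and $|\nabla^k\psi|\le C\rho^{2-n-k}$ for $k\ge1$. Also
\[
|z-z'|=a|\psi(\rho)-\psi(R)|\le Cr\rho^{1-n}.
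\]
Each of the three terms is therefore $O(a\Lambda\rho^{1-n})$, and the same bounds hold for the scaled H\"older norms. The lower end is treated in the same way. This proves \eqref{eq:err}.

\emph{The correction.} Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2)$. Consider the equation
\begin{equation}\label{eq:fix}
w=\mathcal G\big[\zeta(\rho/R)\,(\mathcal Lw-\mathcal E(w))\big]
\end{equation}
on the ball $\norm w_{2,3/2}\le C_2a\Lambda$. For such $w$ we have $\norm{v_0+w}_{2,1}=O(r\Lambda)$ on $\rho\le3R$. After dilating a ball of radius $\rho/2$ to unit size, the catenoid has uniformly bounded geometry, the displacement is $O(r\Lambda)$ in $C^{2,\alpha}$, and the metric is Euclidean up to $O(r)$. So on $\rho\le2R$ the derivative of $\mathcal E$ differs from $\mathcal L$ by an operator of norm $O(r\Lambda)$ from $\norm\cdot_{2,3/2}$ to $\norm\cdot_{0,-1/2}$.

By \eqref{eq:small}, \eqref{eq:err} and Lemma \ref{lem:cat}, the right side of \eqref{eq:fix} is a contraction of the ball, for a fixed large $C_2$ and small $r$. Its fixed point satisfies $\mathcal E(w)=0$ on $\rho\le R$.

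\emph{The hypersurface.} Return to the original scale. Let $w^\pm$ be the restrictions of $w$ to the two ends, and put
\[
s^\pm(x)=\zeta(|x|/r)\big(a\psi(|x|/a)-h+aw^\pm(x/a)\big).
\]
Define $D$ to be $a\,\mathcal C_{v_0+w}$ over $|x|\le r$, and the union of the two graphs $t=\pm(h+\phi^\pm+s^\pm)$ over $r/2\le|x|\le3r$. The two descriptions agree on the overlap. On $|x|\ge r/2$ put
\[
\mu^\pm=H^\pm-H_D,
\]
where $H_D$ is the mean curvature of $D$ on the corresponding end. This function vanishes for $r/2\le|x|\le r$, because $\mathcal E(w)=0$ there, and it vanishes for $|x|\ge2r$. Extend it by zero.

Suppose that $H^\pm=\mu^\pm$. Then $H_D=0$ on $|x|\ge r$ by definition. On $|x|\le r$ we have $H^\pm=0$, so $H_D=0$ there by $\mathcal E(w)=0$. This proves (i).

On $r/2\le|x|\le2r$ and for $k\le2$,
\[
|\nabla^ks^\pm|_r\le C\big(m+C_2\Lambda R^{-1/2}\big)r^{2-k}.
\]
The graphs have slope $O(r\Lambda)$, and $|\nabla^2\phi^\pm|_r\le\Lambda$. So the formula for the mean curvature gives
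\[
\mu^\pm=\Delta s^\pm+O(r\Lambda)\qquad\text{on }r\le|x|\le2r
\]
in the norm $|\cdot|_r$. With \eqref{eq:small} this proves the first bound in (ii). By the divergence theorem,
\[
\int_{r\le|x|\le2r}\Delta s^\pm\,dx=-c_nr^{n-1}\big(\psi'(R)+O(a\Lambda R^{1/2})\big)=-c_na^{n-1}+o(r^n).
\]
Here we used $\psi'(R)=R^{1-n}(1+o(1))$ and $a\Lambda R^{1/2}=r\Lambda R^{-1/2}$. This completes (ii).

For (iii), take a convergent sequence of data. The corresponding functions $w$ have a subsequence which converges in $C^2_{\mathrm{loc}}$. Its limit lies in the ball used above and satisfies the orthogonality conditions defining $\mathcal G$. It therefore solves \eqref{eq:fix} for the limiting data. By uniqueness of the fixed point the whole sequence converges, and so do the functions $\mu^\pm$.
\end{proof}

\begin{thebibliography}{CLLT}

\bibitem[ABN]{ABN} S. Alexakis, T. Balehowsky and A. Nachman, \emph{Determining a Riemannian metric from minimal areas}, Adv. Math. 366 (2020), 107025.

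\bibitem[ALLS]{ALLS} S. Alvarez, T. Lefeuvre, B. Lowe and G. A. Smith, \emph{Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three}, arXiv:2609.29470.

\bibitem[BLST]{BLST} L. Busch, T. Liimatainen, M. Salo and L. Tzou, \emph{Generalized boundary rigidity and minimal surface transform}, arXiv:2510.23366.

\bibitem[CLLT]{CLLT} C. I. C\^arstea, M. Lassas, T. Liimatainen and L. Tzou, \emph{Recovering a Riemannian manifold from minimal surface areas}, arXiv:2610.13405.

\bibitem[CLT]{CLT} C. I. C\^arstea, T. Liimatainen and L. Tzou, \emph{The Calder\'on problem on Riemannian surfaces and of minimal surfaces}, arXiv:2406.16944.

\bibitem[CK]{CK} O. Chodosh and D. Ketover, \emph{Asymptotically flat three-manifolds contain minimal planes}, Adv. Math. 337 (2018).

\bibitem[CrK]{CrK} C. Croke and B. Kleiner, \emph{Conjugacy and rigidity for manifolds with a parallel vector field}, J. Differential Geom. 39 (1994).

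\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[FP]{FP} S. Fakhi and F. Pacard, \emph{Existence result for minimal hypersurfaces with a non-zero finite number of planar ends}, Manuscripta Math. 103 (2000).

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[HL]{HL} F. R. Harvey and H. B. Lawson, \emph{$p$-convexity, $p$-plurisubharmonicity and the Levi problem}, Indiana Univ. Math. J. 62 (2013).

\bibitem[IMN]{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018), 963--972.

\bibitem[KY]{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. 132 (2010).

\bibitem[LLS]{LLS} M. Lassas, T. Liimatainen and M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. 377 (2020).

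\bibitem[LMN]{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018), 933--961.

\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985).

\bibitem[MNS]{MNS} F. C. Marques, A. Neves and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019), 421--443.

\bibitem[MR]{MR} L. Mazet and H. Rosenberg, \emph{Minimal planes in asymptotically flat three-manifolds}, J. Differential Geom. 120 (2022).

\bibitem[MPP]{MPP} R. Mazzeo, F. Pacard and D. Pollack, \emph{Connected sums of constant mean curvature surfaces in Euclidean 3 space}, J. Reine Angew. Math. 536 (2001).

\bibitem[OAI]{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, \texttt{github.com/openai/math}.

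\bibitem[RT]{RT} S. Ryu and T. Takayanagi, \emph{Holographic derivation of entanglement entropy from the anti-de Sitter space/conformal field theory correspondence}, Phys. Rev. Lett. 96 (2006), 181602.

\bibitem[Sh]{Sh} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).

\bibitem[Wa]{Wa} Z. Wang, \emph{Existence of minimal hypersurfaces with non-empty free boundary for generic metrics}, arXiv:1909.01787.

\end{thebibliography}

\end{document}
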